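\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Lozenge Tilings with Threefold Symmetry: An Elliptic $q$-TSPP Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The orbit-counting formula for totally symmetric plane partitions was conjectured by Andrews and Robbins and proved, with extensive computer assistance, by Koutschan, Kauers and Zeilberger. We show that it is a limiting case of a more general product formula, in which lozenges are weighted by theta functions. We also prove an elliptic extension of the Macdonald--Mills--Robbins--Rumsey formula for cyclically symmetric plane partitions. All computations are done by hand. In particular, we obtain a computer-free proof of the $q$-TSPP theorem.
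\end{abstract}

\maketitle

\section{Introduction}

MacMahon's theorem \cite{M} states that the plane partitions in an $a\times b\times c$ box have the volume generating function
\begin{equation}\label{eq:mac}
\sum_\pi q^{|\pi|}=\prod_{i=1}^{a}\prod_{j=1}^{b}\prod_{k=1}^{c}\frac{1-q^{i+j+k-1}}{1-q^{i+j+k-2}}.
\end{equation}
These plane partitions correspond to the lozenge tilings of a hexagon \cite{DT}. Much of the work on lozenge tilings asks how far the region and the weights can be changed before such a product formula is lost.

Ciucu, Eisenk\"olbl, Krattenthaler and Zare \cite{CEKZ} removed a triangle from the center of the hexagon. Rosengren \cite{R} extended their result to weights of the form $(q^s+q^{-s})/2$, and Byun and Lai \cite{BL} found product formulas with the same weights for hexagons with intrusions. These weights and the volume weight are both degenerations of the elliptic weights of Borodin, Gorin and Rains \cite{BGR}, for which \eqref{eq:mac} still has a product analogue (see also \cite{Be,Sch}). The search for further weights that give product formulas is among the open problems collected by Lai \cite{L}.

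One can also impose symmetry \cite{Sta,Kr}. The two hardest $q$-enumerations of symmetry classes are those involving the rotation of order three. The formula for cyclically symmetric plane partitions was conjectured by Macdonald and proved by Mills, Robbins and Rumsey \cite{MRR}. For the totally symmetric plane partitions (TSPPs) in an $n\times n\times n$ box, Andrews and Robbins conjectured that
\begin{equation}\label{eq:qtspp}
\sum_\pi q^{|\pi/S_3|}=\prod_{1\le i\le j\le k\le n}\frac{1-q^{i+j+k-1}}{1-q^{i+j+k-2}},
\end{equation}
where $|\pi/S_3|$ is the number of orbits of unit cubes. Okada \cite{O} reduced \eqref{eq:qtspp} to a determinant evaluation, and Stembridge \cite{St2} proved the case $q=1$. The full conjecture stayed open for more than twenty-five years. Koutschan, Kauers and Zeilberger \cite{KKZ} finally evaluated Okada's determinant using very large computer-generated recurrences. We are not aware of a proof of \eqref{eq:qtspp} that avoids the computer, or of a generalization with a further parameter.

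This paper provides both. We prove a product formula for TSPPs whose weights depend on an elliptic curve and a point on it, and \eqref{eq:qtspp} is its limit as the curve degenerates. We do the same for cyclically symmetric plane partitions. To our knowledge both formulas are new. Neither proof uses the known limiting case.

The proof starts from Okada's reduction to a Pfaffian. The ratio of two consecutive Pfaffians can be read off from a vector that almost lies in the kernel. We construct this vector from solutions of the Kasteleyn equation on the whole hexagon, using three difference operators attached to its three mirror lines. The construction works because these three operators add up to zero. The idea of letting difference operators act on the kernel of a Kasteleyn matrix comes from Okounkov \cite{Ok}, who used it for the volume weight. Related elliptic operators appear in \cite{BGR}.

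Section 2 defines the weights, states the two formulas, and derives their classical limits. Section 3 collects the known facts that we use. Sections 4 and 5 contain the proofs.

\section{The weights and statement of the main results}

Fix $\tau$ with $\operatorname{Im}\tau>0$, and let
\[
\theta(z)=2\sum_{r\ge0}(-1)^re^{\pi i\tau(r+1/2)^2}\sin\big((2r+1)z\big)
\]
be Jacobi's odd theta function. For a parameter $\eta$ we set
\begin{equation}
[x]=\theta(\eta x),\qquad a_x=\theta\Big(\eta x+\frac{2\pi}3\Big),\qquad \gamma_x=\frac{a_{-2x}}{a_x},\qquad \{x\}=[x]\,a_xa_{-x},
\end{equation}
and $[n]!=[1][2]\cdots[n]$. All identities below are identities of meromorphic functions of $\eta$.

The three long diagonals cut a regular hexagon of side $n$ into six triangles. A totally symmetric tiling is determined by its restriction to one of them, which we call $\Delta_n$. Lozenges may protrude halfway across the two sides of $\Delta_n$ that lie on the diagonals.

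Label the unit triangles oriented like $\Delta_n$ by $\triangle_{ij}$, where $i,j\ge1$ and $i+j\le n+1$. The labels are chosen so that the $\triangle_{i1}$ lie along the first free side and the $\triangle_{1j}$ along the second. The other unit triangles are $\triangledown_{ij}$, where $i,j\ge1$ and $i+j\le n$. The triangle $\triangledown_{ij}$ is adjacent to $\triangle_{i+1,j}$, $\triangle_{i,j+1}$ and $\triangle_{ij}$. We assign the following weights:
\[
\begin{array}{l|l}
\text{piece}&\text{weight}\\ \hline
\text{lozenge }\triangledown_{ij}\cup\triangle_{i+1,j}&a_{-i-2j}\\
\text{lozenge }\triangledown_{ij}\cup\triangle_{i,j+1}&a_{2i+j}\\
\text{lozenge }\triangledown_{ij}\cup\triangle_{ij}&a_{j-i}\\
\text{half-lozenge }\triangle_{i1}\text{ protruding across the first side}&\gamma_{-i}\\
\text{half-lozenge }\triangle_{1j}\text{ protruding across the second side}&\gamma_{j}
\end{array}
\]
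The weight of a tiling is the product of the weights of its pieces. Let $\mathcal T_n$ be the sum of the weights of all tilings of $\Delta_n$, with $\mathcal T_0=1$.

\begin{thm}\label{thm:ts}
For every $n\ge0$,
\begin{equation}\label{eq:ts}
\mathcal T_n=\prod_{1\le i<j\le n}a_{i+j-n-1}\prod_{1\le i\le j\le k\le n}\frac{[i+j+k-1]}{[i+j+k-2]}.
\end{equation}
\end{thm}

For example, the five TSPPs with $n=2$ give
\[
(\gamma_1+\gamma_{-1})(\gamma_2a_{-3}+\gamma_{-2}a_3)+\gamma_2\gamma_{-2}a_0=a_0\,[5]/[1].
\]

To state the second result we use symmetric coordinates. For $k\in\Z^3$, put
\[
|k|=k_1+k_2+k_3,\qquad s_i(k)=k_{i+1}-k_{i+2},
\]
with indices taken modulo $3$. We call $|k|$ the \emph{degree} of $k$, and we write $e_1,e_2,e_3$ for the unit vectors. For any fixed $d$, the triples of degrees $d$ and $d+1$ label the unit triangles of the plane, and a triple $k$ of degree $d+1$ is adjacent to the three triples $k-e_i$. We give the lozenge $\{k,k-e_i\}$ the weight $a_{s_i(k)}$.

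For $d=1$, the inequalities $1-n\le k_i\le n$ define a regular hexagon $H_n$ of side $n$. A cyclic shift of the coordinates rotates $H_n$ by $120^\circ$ and preserves the weights. A rotation-invariant tiling is weighted by taking one factor for each orbit of lozenges. Let $\mathcal C_n$ be the sum of the weights of these tilings.

\begin{thm}\label{thm:cs}
For every $n\ge0$,
\begin{equation}\label{eq:cs}
\mathcal C_n=\prod_{i,j=1}^na_{i-j}\ \prod_{i=0}^{n-1}\frac{\{i+\frac23\}}{\{i+\frac13\}}\cdot\frac{[3i+1]!}{[n+i]!}.
\end{equation}
\end{thm}

The weights $a_s$ are the rotation-invariant specialization of the weights of \cite{BGR}. The half-lozenge weights $\gamma_s$ are the additional ingredient needed for the mirror lines. When $\tau\to i\infty$, we may replace $\theta$ by the sine function, and we obtain formulas with trigonometric weights in the spirit of \cite{BL,R}. The opposite limit gives the classical results.

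\begin{cor}
Formula \eqref{eq:qtspp} holds, and so does the formula of Macdonald, Mills, Robbins and Rumsey.
\end{cor}

\begin{proof}
The empty plane partition corresponds to the tiling in which every $\triangledown_{ij}$ is paired with $\triangle_{i+1,j}$ and every $\triangle_{1j}$ protrudes across the second side. Consider a cube $(x_1,x_2,x_3)$ with $x_1\le x_2\le x_3$, and put $r=x_3-x_2$ and $s=x_2-x_1$. Adding the orbit of this cube flips the pieces around one lattice vertex of $\Delta_n$. The weight is multiplied by
\begin{equation}\label{eq:flip}
\frac{\gamma_{-1}}{\gamma_1},\qquad
\frac{\gamma_{-r-1}\,a_{1-r}}{\gamma_{-r}\,a_{-r-2}},\qquad
\frac{\gamma_s\,a_{s+2}}{\gamma_{s+1}\,a_{s-1}},\qquad
\frac{a_{-r-2s}\,a_{2r+s+2}\,a_{s-r+1}}{a_{-r-2s-2}\,a_{2r+s}\,a_{s-r-1}}
\end{equation}
in the cases $r=s=0$, $r>s=0$, $s>r=0$ and $r,s>0$, respectively.

Take $\tau=i\epsilon$ and $\eta=-\frac\epsilon2\log q$ with $0<q<1$. Poisson summation gives
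\[
\theta(z)=\epsilon^{-1/2}\sum_{r\in\Z}(-1)^r\exp\Big(-\frac{(z-(r+\frac12)\pi)^2}{\pi\epsilon}\Big).
\]
Hence, as $\epsilon\to0^+$,
\[
[x]\sim C_\epsilon\,(q^{-x/2}-q^{x/2}),\qquad a_x\sim C'_\epsilon\, q^{x/6},\qquad \gamma_x\to q^{-x/2}.
\]
The constants $C_\epsilon$ and $C'_\epsilon$ cancel from \eqref{eq:ts}, and all four ratios in \eqref{eq:flip} tend to $q$. This proves \eqref{eq:qtspp} up to a power of $q$. That power is trivial because both sides tend to $1$ as $q\to0$.

In the same limit, a rotation-invariant tiling has weight proportional to $Q^{|\pi|}$, where $Q=q^{1/3}$. So \eqref{eq:cs} becomes
\[
\sum_\pi Q^{|\pi|}=\prod_{i=0}^{n-1}\frac{1-Q^{3i+2}}{1-Q^{3i+1}}\cdot\frac{(Q^3;Q^3)_{3i+1}}{(Q^3;Q^3)_{n+i}},
\]
where $(q;q)_r=(1-q)\cdots(1-q^r)$. This is the formula of \cite{MRR}.
\end{proof}

\section{Some previous results}

Put $u=2\pi/(3\eta)$. The function $[x]$ is odd and has period $3u$, and
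\[
[x+u]=a_x,\qquad [x+2u]=[x-u]=-a_{-x}.
\]
We call a function $\phi(z)=C\,[z-\zeta_1][z-\zeta_2][z-\zeta_3]$ a \emph{cubic of level $d$} if $\zeta_1+\zeta_2+\zeta_3\in d+3u\Z$. The following identity of Weierstrass \cite[Chapter XX]{WW} says that the residues of the elliptic function $\phi(z)/\prod_i[z-z_i]$ add up to zero.

\begin{lem}\label{lem:W}
If $\phi$ is a cubic of level $d$ and $z_1+z_2+z_3\in d+3u\Z$, then
\[
[z_2-z_3]\phi(z_1)+[z_3-z_1]\phi(z_2)+[z_1-z_2]\phi(z_3)=0.
\]
\end{lem}

By the duplication formula, the even function $\psi(z)=[2z]/[z]$ is a cubic of level $0$, with zeros at the three half-periods. Its translates by multiples of $u$ also have level $0$. We have
\begin{equation}\label{eq:psi}
\psi(x+u)=-\gamma_x,\qquad \psi(x-u)=-\gamma_{-x},\qquad \psi(x)=\gamma_x+\gamma_{-x}.
\end{equation}
The first two identities are immediate. The third is Lemma \ref{lem:W} for $\phi=\psi$ and $(z_1,z_2,z_3)=(u+x,u-x,-2u)$.

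Next apply the lemma with $(z_1,z_2,z_3)=(u,x,2x)$ and $\phi(z)=[z]^2[z-u-3x]$. This gives $[2x]^2a_xa_{-x}-[x]^2a_{2x}a_{-2x}=[3x][x]a_0^2$, that is,
\begin{equation}\label{eq:delta}
\delta_x:=(\gamma_x+\gamma_{-x})^2-\gamma_x\gamma_{-x}=\frac{[3x]\,a_0^2}{[x]\,a_xa_{-x}}.
\end{equation}

We write $J$ for the square matrix with entries $\sgn(j-i)$ and $\one$ for the column of ones, each of whatever size is needed.

\begin{thm}[Okada \cite{O}; see also \cite{St1}]\label{thm:minor}
Let $X$ be a matrix with $n$ rows and at least $n$ columns. Put $S=XJX^t$ and $b=X\one$. The sum of all $n\times n$ minors of $X$ equals
\[
\Pf S\quad\text{if $n$ is even},\qquad \Pf\begin{pmatrix}0&b^t\\-b&S\end{pmatrix}\quad\text{if $n$ is odd}.
\]
\end{thm}

\begin{thm}[Kasteleyn--Percus; see \cite{Ku}]\label{thm:kast}
Suppose that every bounded face of a connected plane bipartite graph has length $2$ modulo $4$, and that the two color classes have the same size. Then the determinant of the weighted bipartite adjacency matrix is, up to sign, the generating function of the perfect matchings.
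\end{thm}

\section{Proof of Theorem \ref{thm:ts}}

We prove a recurrence from $\mathcal T_{N-2}$ to $\mathcal T_N$. Subsection 4.1 reduces it to finding one vector. Subsections 4.2 and 4.3 study solutions of the Kasteleyn equation on hexagons. Subsection 4.4 builds a special solution, and Subsection 4.5 turns it into the required vector.

By analytic continuation, we may assume that $\eta$ is a real irrational multiple of $\pi$ and is as small as we like in terms of $N$. Then $a_s\ne0$ for all integers $s$, and $[s]\neq0$ for all integers $s\ne0$. As $\eta\to0$, we have $a_s\to a_0\ne0$ and $\gamma_s\to1$. In particular $\mathcal T_n\neq0$ for $n\le N$. The symbol $\pm$ denotes a sign that does not depend on $\eta$.

Define $A_s$ for all $s\in\Z$ by $A_0=1$ and $A_s=a_sA_{s-1}$. For $s\ge0$, put
\[
P_s=A_s/A_{-s-1}=a_{-s}a_{-s+1}\cdots a_s.
\]

\subsection{Reduction to a Pfaffian}
Let $E_n$ be the weight of the tiling of $\Delta_n$ that corresponds to the empty plane partition, and let $T_n=\mathcal T_n/E_n$. For $n\geq1$,
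\begin{equation}\label{eq:E}
E_n/E_{n-1}=\gamma_n\,a_{-n-1}\cdots a_{-2n+1}=\gamma_nA_{-n-1}/A_{-2n}.
\end{equation}

Consider paths with the steps $(i+1,j)\to(i,j)$ and $(i+1,j)\to(i,j+1)$, of weights $a_{j-i}/a_{-i-2j}$ and $a_{2i+j}/a_{-i-2j}$, respectively. Let $Z_{ij}$ be $\gamma_{-i}/\gamma_j$ times the total weight of the paths from $(i,1)$ to $(1,j)$. The matrix $Z$ is lower triangular.

Superimposing a tiling on the empty one gives a family of nonintersecting paths. The paths start at the half-lozenges on the first side and end at those $\triangle_{1j}$ that do not protrude across the second side. This is a bijection, and the Lindstr\"om--Gessel--Viennot lemma \cite{St1} gives
\begin{equation}\label{eq:minors}
T_n=\sum_{\substack{\mathcal I,\mathcal J\subseteq\{1,\dots,n\}\\|\mathcal I|=|\mathcal J|}}\det Z_{\mathcal I,\mathcal J}.
\end{equation}

Put $Y_{ij}=(-1)^{i-1}Z_{ij}$ for $1\le i,j\le N$. Suppose that numbers $\ell(i,j)$, with $i,j\ge1$ and $i+j\le N+1$, satisfy
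\begin{equation}\label{eq:rel}
a_{-i-2j}\,\ell(i+1,j)+a_{2i+j}\,\ell(i,j+1)+a_{j-i}\,\ell(i,j)=0\qquad(i+j\le N).
\end{equation}
The values $\ell(1,j)$ can be chosen freely, and iterating \eqref{eq:rel} gives
\begin{equation}\label{eq:Y}
\gamma_{-i}\,\ell(i,1)=\sum_{j}Y_{ij}\,\gamma_j\,\ell(1,j).
\end{equation}
Finally, let $U=J+\one\one^t$, so that $(Ux)_i=x_i+2\sum_{j>i}x_j$.

\begin{lem}\label{lem:ratio}
Let $N\ge2$, $x\in\mathbb C^N$ and $y=Y^tx$. Suppose that $\sum_ix_i+\sum_jy_j=0$ and that the first $N-2$ entries of $\varepsilon=Ux-YUy$ vanish. Then
\[
\varepsilon_{N-1}=x_N\,T_N/T_{N-2}.
\]
\end{lem}

\begin{proof}
Let $X$ be the $N\times2N$ matrix formed by the columns of $Y$ in reverse order, followed by the identity matrix. Its maximal minors are exactly the terms of \eqref{eq:minors}. Indeed, for $|\mathcal I|=r$, the signs coming from the reversal, from the Laplace expansion and from the definition of $Y$ multiply to
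\[
(-1)^{\binom r2}\,(-1)^{\sum\mathcal I-\binom{r+1}2}\,(-1)^{\sum\mathcal I-r}=1.
\]
So $T_N$ is the Pfaffian of Theorem \ref{thm:minor}, with
\[
S=J-YJY^t+Y\one\one^t-\one\one^tY^t,\qquad b=\one+Y\one.
\]
Since $Y$ is lower triangular, deleting the last two rows and columns gives the Pfaffian for $T_{N-2}$. The Schur complement of this submatrix is therefore
\[
\frac{T_N}{T_{N-2}}\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
The first hypothesis says that $b^tx=0$, and it implies $Sx=\varepsilon$. Apply the skew matrix to $x$ if $N$ is even, and to $(0,x)$ if $N$ is odd. In both cases only the last two entries of the result can be nonzero, and the Schur complement gives the claim.
\end{proof}

\subsection{Solutions of the Kasteleyn equation}
A function $G$ on a set of triples of degree $d$ is a \emph{solution} if
\begin{equation}\label{eq:K}
a_{s_1(k)}G(k-e_1)+a_{s_2(k)}G(k-e_2)+a_{s_3(k)}G(k-e_3)=0
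\end{equation}
whenever all three values are defined.

Suppose that a solution is known for $k_i<c$. Then \eqref{eq:K} is a two-term recurrence along the row $k_i=c$. Its homogeneous solutions are the multiples of
\begin{equation}\label{eq:Omega}
\Omega_i(k)=(-1)^{k_{i+1}}\frac{A_{s_{i+2}(k)-1}}{A_{s_{i+1}(k)}},
\end{equation}
because
\begin{equation}\label{eq:Omega2}
\Omega_i(k-e_{i+1})=-a_{s_{i+2}(k)}\Omega_i(k),\qquad \Omega_i(k-e_{i+2})=a_{s_{i+1}(k)}\Omega_i(k).
\end{equation}
Thus each row contributes one free constant to a solution.

Let $m,M\in\Z^3$, and put $w_i=M_i-m_i+1$ and $t=|M|-d+1$. These numbers will always be nonnegative. Let $\M_d(m,M)$ be the space of triples $G=(G^1,G^2,G^3)$ with the following properties:
\begin{itemize}
\item $G^i$ is a solution on the half-plane $\{|k|=d,\ k_i\le M_i\}$, and it vanishes for $k_i<m_i$;
\item $G^1$, $G^2$ and $G^3$ agree on the triangle $\{|k|=d,\ k\le M\}$.
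\end{itemize}
An integer in place of $m$ or $M$ stands for the triple with three equal entries. The function $G^i$ has $w_i$ free constants. The triangle has $t$ rows, so its solutions form a space of dimension $t$. Hence
\begin{equation}\label{eq:dim}
\dim\M_d(m,M)\ge w_1+w_2+w_3-2t.
\end{equation}

When the $w_i$ are positive, we define six linear functionals $I_i$ and $O_i$ by
\begin{align*}
G^i&=I_i(G)\,\Omega_i&&\text{on the row }k_i=m_i,\\
G^{i+1}-G^{i+2}&=O_i(G)\,\Omega_i&&\text{on the row }k_i=M_i+1.
\end{align*}
In the second line we use the part of the row where both functions are defined. That definition makes sense because the difference is a solution that vanishes for $k_i\le M_i$.

We have $I_i(G)=0$ if and only if $G\in\M_d(m+e_i,M)$. We have $O_i(G)=0$ if and only if $G$ extends to an element of $\M_d(m,M+e_i)$. To obtain the extension, choose the free constant in the new row of $G^i$ so that it matches the other two functions. This does not change the other five functionals.

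\begin{lem}\label{lem:zero}
If $w_1+w_2+w_3=2t$ and $0\le w_i\le t$ for all $i$, then $\M_d(m,M)=0$.
\end{lem}

\begin{proof}
The common restriction of the $G^i$ to the triangle is supported on the hexagon $m\le k\le M$. It lies in the kernel of the weighted adjacency matrix of this hexagon, whose sides are $t-w_1$, $t-w_2$, $t-w_3$, each occurring twice. The hexagon has a tiling, so by Theorem \ref{thm:kast} the matrix is invertible for small $\eta$. Thus the restriction is zero. Since $w_i\le t$, every row $m_i\le k_i\le M_i$ meets the triangle. Therefore $G^i$ vanishes, row by row.
\end{proof}

Now put $z_i(k)=k_i-iu$, so that $a_{s_i(k)}=[z_{i+1}-z_{i+2}]$. Let $G$ be a solution of degree $d$, and let $\phi$ be a cubic of level $d+1$. Fix $k$ of degree $d+1$. By \eqref{eq:K} and Lemma \ref{lem:W}, both $(G(k-e_i))_i$ and $(\phi(z_i))_i$ are orthogonal to $(a_{s_i(k)})_i$. Their cross product is therefore a multiple of that vector. So we may define $(L_\phi G)(k)$ by any one of the three equations
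\begin{equation}\label{eq:L}
a_{s_i(k)}\,(L_\phi G)(k)=\phi(z_{i+2})\,G(k-e_{i+1})-\phi(z_{i+1})\,G(k-e_{i+2}).
\end{equation}

\begin{lem}\label{lem:L}
If $t\ge1$, then $L_\phi$ maps $\M_d(m,M)$ to $\M_{d+1}(m,M)$, and
\[
I_i(L_\phi G)=\phi(m_i-iu)\,I_i(G),\qquad O_i(L_\phi G)=\phi(M_i+1-iu)\,O_i(G).
\]
\end{lem}

\begin{proof}
Let $|k|=d+2$. Passing from $k$ to $k-e_i$ does not change $s_i$, $z_{i+1}$ or $z_{i+2}$. Hence
\[
\sum_ia_{s_i(k)}(L_\phi G)(k-e_i)=\sum_i\big(\phi(z_{i+2})G(k-e_i-e_{i+1})-\phi(z_{i+1})G(k-e_i-e_{i+2})\big),
\]
and the six terms cancel in pairs. Thus $L_\phi G$ is a solution.

Suppose that a solution vanishes for $k_i<c$ and equals $\Omega_i$ on the row $k_i=c$. Equation \eqref{eq:L} with index $i+1$, together with \eqref{eq:Omega2}, shows that its image vanishes for $k_i<c$ and equals $\phi(c-iu)\Omega_i$ on that row. Apply this to $G^i$ and to $G^{i+1}-G^{i+2}$.
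\end{proof}

\subsection{Two families of symmetric hexagons}
The rotation $\rho$ acts on $\M_d(m,M)$, for integers $m$ and $M$, by
\[
(\rho G)^i(k_1,k_2,k_3)=G^{i-1}(k_2,k_3,k_1).
\]
It satisfies $\rho^3=1$, $I_i(\rho G)=I_{i-1}(G)$ and $O_i(\rho G)=O_{i-1}(G)$. We need the spaces
\[
\mathcal V_n=\M_0(-n,n)\quad(n\ge0),\qquad \mathcal B_n=\M_{-1}(-n,n-1)\quad(n\ge1).
\]

\begin{lem}\label{lem:sym}
The space $\mathcal V_n$ is spanned by a $\rho$-invariant element $v_n$ with $I_1(v_n)=1$. The space $\mathcal B_n$ has dimension $2$, with coordinates $I_1$ and $I_2$, and $1+\rho+\rho^2=0$ on it.
\end{lem}

\begin{proof}
For $\mathcal V_n$ we have $w_i=2n+1$ and $t=3n+1$. For $\mathcal B_n$ we have $w_i=2n$ and $t=3n-1$. By \eqref{eq:dim}, the dimensions are at least $1$ and $2$. By Lemma \ref{lem:zero}, $I_1$ is injective on $\mathcal V_n$ and $(I_1,I_2)$ is injective on $\mathcal B_n$.

All of this remains true at $\eta=0$, where $\rho$ is represented by a rational matrix. The eigenvalues of $\rho$ are cube roots of unity, so they are constant for $\eta$ near $0$. Hence $\rho=1$ on $\mathcal V_n$. On $\mathcal B_n$ we have $\rho\ne1$, because $I_2\circ\rho=I_1$. So its eigenvalues there are the two primitive cube roots of unity.
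\end{proof}

In particular, $I_1+I_2+I_3=0$ and $O_1+O_2+O_3=0$ on $\mathcal B_n$. Let $B_n\in\mathcal B_n$ be the element with $(I_1,I_2,I_3)=(1,-1,0)$, and put
\[
\lambda_n=O_3(v_n),\qquad \mu_n=O_3(B_n).
\]

\begin{lem}\label{lem:values}
We have
\begin{equation}\label{eq:lm}
\lambda_n=\pm\frac{[3n+1]!\,[n]!}{[2n+1]!\,[2n]!}\cdot\frac{P_n}{P_{2n}P_{2n+1}},\qquad
\mu_n=\pm\frac{[3n-1]!\,[n-1]!}{[2n-1]!^{\,2}}\cdot\frac{P_n}{a_0P_{2n-1}P_{2n}},
\end{equation}
and
\begin{equation}\label{eq:OB}
(O_1,O_2,O_3)(B_n)=\frac{\mu_n}{\psi(n)}\,\big(-\gamma_n,\ -\gamma_{-n},\ \gamma_n+\gamma_{-n}\big).
\end{equation}
\end{lem}

\begin{proof}
Let $p=n$ or $p=n-1$. For $0\le l\le n$, consider
\[
\mathcal N_l=\M_{p+l-2n}\big((-n,-n,-p),\ (p+l-n,\ p+l-n,\ p)\big).
\]
Here $w_1=w_2=p+l+1$, $w_3=2p+1$ and $t=2p+l+1$. By \eqref{eq:dim} and Lemma \ref{lem:zero}, $\mathcal N_l$ has dimension $1$ and $I_1$ does not vanish on it. Let $r_l$ be the value of $O_3/I_1$ on $\mathcal N_l$. The space $\mathcal N_n$ is spanned by $v_n$ if $p=n$ and by $B_n$ if $p=n-1$. So we must compute $r_n$.

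For $G\in\mathcal N_0$, apply \eqref{eq:K} at $k=(-n,-n,p+1)$. Put $c=n+p+1$, so that $(s_1,s_2,s_3)(k)=(-c,c,0)$. Since $G^1(k-e_1)=0$ and $G^2(k-e_2)=0$, we get
\[
(G^1-G^2)(k-e_2)=-\frac{a_0}{a_c}\,G^1(k-e_3).
\]
Now $\Omega_3(k-e_2)=\pm A_{c-1}/A_{-c-1}$ and $\Omega_1(k-e_3)=\pm A_{-1}/A_{c-1}$. It follows that
\[
r_0=\pm\frac1{P_c\,A_{c-1}}.
\]

For $l\ge1$, take the cubic
\[
\phi(z)=[z-p-l+n+u]\,[z-p-l+n+2u]\,[z+p+l],
\]
which has level $p+l-2n$. By Lemma \ref{lem:L}, $O_1$ and $O_2$ vanish on $L_\phi\mathcal N_{l-1}$. So the image extends to $\mathcal N_l$, and
\[
\frac{r_l}{r_{l-1}}=\frac{\phi(p+1)}{\phi(-n-u)}=-\frac{[2p+l+1]}{[p+l]}\cdot\frac{a_{n+1-l}\,a_{l-n-1}}{a_{-p-l}\,a_{n-p-l}}.
\]
Multiplying over $l=1,\dots,n$ gives
\[
r_n=\pm\frac1{P_cA_{c-1}}\cdot\frac{[n+2p+1]!\,[p]!}{[2p+1]!\,[n+p]!}\cdot\frac{P_n}{a_0}\cdot\frac{A_{-c}}{A_{n-p-1}}.
\]
Since $A_{c-1}/A_{-c}=P_{c-1}$ and $A_{-1}=1/a_0$, this proves \eqref{eq:lm}.

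For \eqref{eq:OB}, take $\phi(z)=[z+n+u][z+n+2u][z-2n]$, which has level $0$. All three $I_i$ vanish on $L_\phi B_n$. So $L_\phi B_n$ lies in $\mathcal V_{n-1}$ and is $\rho$-invariant. Therefore $\phi(n-iu)\,O_i(B_n)$ does not depend on $i$. For $i=1,2,3$, the values $\phi(n-iu)$ are
\[
-[2n]\,a_{2n}a_n,\qquad -[2n]\,a_{-2n}a_{-n},\qquad [n]\,a_{2n}a_{-2n}.
\]
Together with \eqref{eq:psi}, this gives \eqref{eq:OB}.
\end{proof}

\subsection{The three mirror operators}
For $j=1,2,3$, let $L_j$ be the operator $L_\phi$ with $\phi(z)=\psi(z+ju)$. It acts on solutions of degree $-1$. We have $\rho L_j=L_{j+1}\rho$. Since $L_\phi$ is linear in $\phi$, equation \eqref{eq:psi} gives
\begin{equation}\label{eq:sumL}
L_1+L_2+L_3=0.
\end{equation}
Define
\[
\Pi G=L_2\,\rho G-L_1\,\rho^2G.
\]
For $G\in\mathcal B_n$, the relations \eqref{eq:sumL} and $1+\rho+\rho^2=0$ give
\[
\rho\,\Pi G=L_3\rho^2G-L_2G=-(L_1+L_2)\rho^2G+L_2(\rho G+\rho^2G)=\Pi G.
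\]
So $\Pi G$ is $\rho$-invariant. By Lemma \ref{lem:L}, $I_1(\Pi G)=\psi(-n+u)I_3(G)-\psi(-n)I_2(G)$, and there is a similar formula for $O_1$. Using \eqref{eq:psi}, we obtain for every $i$
\begin{equation}\label{eq:Pi}
I_i(\Pi G)=\gamma_{-n}I_1(G)-\gamma_nI_2(G),\qquad O_i(\Pi G)=\gamma_nO_1(G)-\gamma_{-n}O_2(G).
\end{equation}

\begin{lem}\label{lem:G}
Let $N\ge2$ and $n=N-1$. There is an element $G\in\M_{-1}(-N,N-2)$ such that $\Pi G=0$, $I_1(G)\ne0$, and
\begin{equation}\label{eq:OI}
\frac{O_3(G)}{I_1(G)}=-\frac{\gamma_{-N}\,\mu_N\,\mu_n\,\delta_n}{\gamma_n\gamma_{-n}\,\lambda_n\,\psi(n)}.
\end{equation}
\end{lem}

\begin{proof}
For $r\ge1$, abbreviate $g=\gamma_r$, $h=\gamma_{-r}$ and $\nu=\mu_r/\psi(r)$. Define two elements of $\mathcal B_r$ by
\[
G_r^-=h\,\rho B_r-g\,\rho^2B_r,\qquad G_r^+=h(2g+h)\,\rho B_r+g(g+2h)\,\rho^2B_r.
\]
From \eqref{eq:OB} we obtain the following values:
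\[
\begin{array}{c|cc|cc}
&I_1&I_2&O_1&O_2\\ \hline
\rho B_r&0&1&\nu(g+h)&-\nu g\\
\rho^2B_r&-1&0&-\nu h&\nu(g+h)\\
G_r^-&g&h&\nu h(2g+h)&-\nu g(g+2h)\\
G_r^+&-g(g+2h)&h(2g+h)&\nu\delta_rh&\nu\delta_rg
\end{array}
\]
In particular, $O_3(G_r^+)=-\mu_r\delta_r$.

By \eqref{eq:Pi}, $\Pi G_r^-$ has $I_i=0$ and $O_i=3gh\mu_r$ for all $i$, so it lies in $\mathcal V_{r-1}$. Likewise, $\Pi G_r^+$ has $O_i=0$ and $I_i=-3gh\,\psi(r)$ for all $i$, so it extends to an element of $\mathcal V_r$. Consequently
\[
\Pi G_N^-=\frac{3\gamma_N\gamma_{-N}\,\mu_N}{\lambda_n}\,v_n,\qquad \Pi G_n^+=-3\gamma_n\gamma_{-n}\,\psi(n)\,v_n.
\]
Regard both $G_N^-$ and $G_n^+$ as elements of $\M_{-1}(-N,N-2)$, by restriction. Then
\[
G=G_N^-+\frac{\gamma_N\gamma_{-N}\,\mu_N}{\gamma_n\gamma_{-n}\,\lambda_n\,\psi(n)}\,G_n^+
\]
satisfies $\Pi G=0$. In this space $I_1$ reads the row $k_1=-N$, where $G_n^+$ vanishes. So $I_1(G)=\gamma_N$. The functional $O_3$ reads the row $k_3=N-1$, where the components of $G_N^-$ agree. So only $G_n^+$ contributes to $O_3(G)$, and \eqref{eq:OI} follows.
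\end{proof}

\subsection{Folding the hexagon onto the triangle}
Let $G$ be as in Lemma \ref{lem:G}. For $i,j\ge0$, put
\[
\alpha_i=G^1(-i,0,i-1),\qquad \beta_j=G^2(0,-j,j-1).
\]
These numbers vanish for $i,j>N$. For $1\le i,j\le N$, put
\[
x_i=\alpha_i-\alpha_{i+1},\qquad y_j=\beta_j-\beta_{j+1}.
\]
Then $(Ux)_i=\alpha_i+\alpha_{i+1}$ and $(Uy)_j=\beta_j+\beta_{j+1}$. We check the hypotheses of Lemma \ref{lem:ratio} in three steps.

\smallskip
\emph{Step 1: $\sum x_i+\sum y_j=0$.} Since $\Pi G=0$, we can define a solution $H$ of degree $0$ by
\[
H=(L_1\rho^2G)^3=(L_2\rho G)^3.
\]
It vanishes for $k_3<-N$. Put $f(i,j)=H(j,i,-i-j)$ for $i,j\ge0$. Note that
\[
(\rho^2G)^3(k)=G^1(k_3,k_1,k_2),\qquad (\rho G)^3(k)=G^2(k_2,k_3,k_1).
\]
Evaluate the first expression for $H$ at $(0,i,-i)$, using \eqref{eq:L} with index $1$. Evaluate the second at $(j,0,-j)$, using index $2$. By \eqref{eq:psi}, the results are
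\begin{equation}\label{eq:wall}
a_{2i}f(i,0)=-\gamma_{-i}(\alpha_i-\alpha_{i+1}),\qquad a_{-2j}f(0,j)=\gamma_j(\beta_j-\beta_{j+1}).
\end{equation}
For $i=j=0$ this gives $\alpha_1-\alpha_0=\beta_0-\beta_1$. We also have $\alpha_0=\beta_0$, and \eqref{eq:K} at the origin gives $\alpha_0+\alpha_1+\beta_1=0$. Hence $3\alpha_0=0$, and so
\[
\textstyle\sum x_i+\sum y_j=\alpha_1+\beta_1=0.
\]

\smallskip
\emph{Step 2: $y=Y^tx$.} For $i,j\ge1$, equation \eqref{eq:K} for $H$ at $(j,i,1-i-j)$ reads
\[
a_{1-i-2j}f(i-1,j)+a_{2i+j-1}f(i,j-1)+a_{j-i}f(i,j)=0.
\]
Multiply it by $\ell(i,j)$, where $\ell$ is any solution of \eqref{eq:rel}, and sum over $i+j\le N+1$. For $i,j\ge1$ with $i+j\le N$, the coefficient of $f(i,j)$ in the sum is the left side of \eqref{eq:rel}, which is zero. For $i+j=N+1$ we have $f(i,j)=0$. What remains is
\[
\sum_{i=1}^Na_{2i}f(i,0)\,\ell(i,1)+\sum_{j=1}^Na_{-2j}f(0,j)\,\ell(1,j)=0.
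\]
By \eqref{eq:wall}, this says that $\sum_ix_i\gamma_{-i}\ell(i,1)=\sum_jy_j\gamma_j\ell(1,j)$. Since the values $\ell(1,j)$ are arbitrary, \eqref{eq:Y} gives $y=Y^tx$.

\smallskip
\emph{Step 3: the vector $\varepsilon$.} Equation \eqref{eq:K} for $G^1$ at $(-i,0,i)$, and for $G^2$ at $(0,-j,j)$, gives
\[
(Ux)_i=-\gamma_{-i}\,G^1(-i,-1,i),\qquad (Uy)_j=-\gamma_j\,G^2(-1,-j,j).
\]
The function $\ell(i,j)=G^2(-i,-j,i+j-1)$ satisfies \eqref{eq:rel}, which is \eqref{eq:K} at $(-i,-j,i+j)$. So \eqref{eq:Y} gives $(YUy)_i=-\gamma_{-i}\,G^2(-i,-1,i)$. Therefore
\[
\varepsilon_i=-\gamma_{-i}\,(G^1-G^2)(-i,-1,i).
\]
This vanishes for $i\le N-2$, as required.

\smallskip
We now evaluate the two numbers in Lemma \ref{lem:ratio}. With $n=N-1$, the definitions of $O_3$ and $I_1$ and formula \eqref{eq:Omega} give
\[
\varepsilon_{N-1}=\pm\gamma_{-n}\frac{A_{2n-1}}{A_{-n-1}}\,O_3(G),\qquad x_N=\alpha_N=\frac{A_{-N-1}}{A_{2N-1}}\,I_1(G).
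\]
Lemma \ref{lem:ratio}, together with \eqref{eq:E} and \eqref{eq:OI}, yields
\begin{align*}
\frac{\mathcal T_N}{\mathcal T_{N-2}}&=\pm\gamma_N\gamma_n\gamma_{-n}\,P_{2n-1}P_{2N-1}\,\frac{O_3(G)}{I_1(G)}\\
&=\pm\big(\gamma_N\gamma_{-N}P_{2N-1}\,\mu_N\big)\cdot\frac{P_{2n-1}\,\mu_n\,\delta_n}{\lambda_n\,\psi(n)}.
\end{align*}
Use \eqref{eq:lm}, \eqref{eq:delta} and $\gamma_N\gamma_{-N}=P_{2N}P_{N-1}/(P_{2N-1}P_N)$. Up to sign, the two factors are
\[
\frac{[3n+2]!\,[n]!}{[2n+1]!^{\,2}}\cdot\frac{P_n}{a_0P_{2n+1}}\qquad\text{and}\qquad \frac{[2n+1][2n]}{[3n+1][n]}\cdot\frac{a_0P_{2n+1}}{a_na_{-n}}.
\]
Their product gives
\begin{equation}\label{eq:rec}
\frac{\mathcal T_N}{\mathcal T_{N-2}}=P_{N-2}\,\frac{[3N-1]\,[3N-3]!\,[N-2]!}{[2N-1]!\,[2N-3]!}.
\end{equation}
The sign is $+$ because, as $\eta\to0$, both sides tend to positive multiples of $a_0^{2N-3}$.

It remains to compare this with the right side of \eqref{eq:ts}. In passing from $N-2$ to $N$, the first product there is multiplied by $P_{N-2}$. In the second product, the factors with a given value of $k$ telescope in $i$ to
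\[
\prod_{j=1}^k\frac{[k+2j-1]}{[k+j-1]}.
\]
For $k=N-1$ and $k=N$ together, the numerators are $[N],[N+1],\dots,[3N-3]$ and $[3N-1]$. The denominators multiply to $[2N-1]!\,[2N-3]!/([N-1]!\,[N-2]!)$. So the right side of \eqref{eq:ts} also satisfies \eqref{eq:rec}.

Finally, $\mathcal T_0=1$, and $\mathcal T_1=\gamma_1+\gamma_{-1}=[2]/[1]$ by \eqref{eq:psi}. Theorem \ref{thm:ts} follows by induction. \qed

\section{Proof of Theorem \ref{thm:cs}}

We keep the assumptions on $\eta$ and the notation of Section 4. The dual graph of $H_n$ modulo rotation is planar. Its bounded faces are hexagons, except for one face of length two at the center. Let $K_n$ be its weighted bipartite adjacency matrix, which is the operator \eqref{eq:K} acting on rotation-invariant functions. Theorem \ref{thm:kast} gives $\mathcal C_n=\pm\det K_n$.

The function $\phi(z)=\{z-\frac13\}$ is a cubic of level $1$ and has period $u$. Hence $L_\phi$ commutes with $\rho$. Lemma \ref{lem:W} at $(z_1,z_2,z_3)=(1-u,-2u,-3u)$ gives
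\[
\mathcal C_1=a_1+a_{-1}=a_0\{\tfrac23\}/\{\tfrac13\},
\]
which is \eqref{eq:cs} for $n=1$.

Let $n\ge1$, and put $G=L_\phi v_n\in\M_1(-n,n)$. This element is $\rho$-invariant, and Lemma \ref{lem:L} gives
\[
I_1(G)=-\{n+\tfrac13\},\qquad O_3(G)=\lambda_n\{n+\tfrac23\}.
\]
Define a rotation-invariant function $F$ on the triples of degree $1$ in $H_{n+1}$ as follows. Where all $k_i\le n$, it is the common value of the $G^i$. On the row $k_3=n+1$ it is $G^2$, and on the other two outer rows it is determined by rotation. Extend $F$ by zero outside $H_{n+1}$.

Then $F$ satisfies \eqref{eq:K} throughout $H_{n+1}$, except on the orbit of $k^*=(-n,1,n+1)$. At $k^*$, the term $a_{-n}G^2(k^*-e_1)$ is missing. Since $G^1(k^*-e_1)=0$, we get
\[
(K_{n+1}F)(k^*)=a_{-n}\,O_3(G)\,\Omega_3(k^*-e_1)=\pm\frac{A_{2n+1}}{A_{-n-1}}\,O_3(G).
\]
On the other hand,
\[
F(k^*-e_3)=I_1(G)\,\Omega_1(k^*-e_3)=\pm\frac{A_{-n-2}}{A_{2n}}\,I_1(G).
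\]
By Cramer's rule,
\[
F(k^*-e_3)\det K_{n+1}=\pm(K_{n+1}F)(k^*)\,D,
\]
where $D$ is the minor of $K_{n+1}$ obtained by deleting the orbits of $k^*$ and $k^*-e_3$.

Deleting these two orbits forces lozenges along the boundary:
\begin{itemize}
\item along the side $k_3=n+1$, with weights $a_{-n-1},\dots,a_{-2n-1}$;
\item then along the side $k_1=-n$, with weights $a_{-n-2},\dots,a_{-2n}$.
\end{itemize}
After these lozenges and their rotations are removed, the hexagon $H_n$ remains. Hence
\[
D=\pm\frac{A_{-n-1}}{A_{-2n-2}}\cdot\frac{A_{-n-2}}{A_{-2n-1}}\,\mathcal C_n.
\]
Combining these formulas with \eqref{eq:lm}, we find
\[
\frac{\mathcal C_{n+1}}{\mathcal C_n}=\pm P_{2n}P_{2n+1}\frac{O_3(G)}{I_1(G)}=P_n\,\frac{\{n+\frac23\}}{\{n+\frac13\}}\cdot\frac{[3n+1]!\,[n]!}{[2n+1]!\,[2n]!}.
\]
The sign is again fixed by letting $\eta\to0$. Now multiply these ratios, and use
\[
\prod_{i=0}^{n-1}P_i=\prod_{i,j=1}^na_{i-j},\qquad \prod_{i=0}^{n-1}\frac{[2i]!\,[2i+1]!}{[i]!}=\prod_{i=0}^{n-1}[n+i]!.
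\]
This gives \eqref{eq:cs} and completes the proof. \qed

\end{document}
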